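\documentclass[12pt, oneside]{amsart}
\usepackage{geometry}
\usepackage{amsmath, amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}

\title[Global Brascamp-Lieb type restriction estimates]{Global Brascamp-Lieb type restriction estimates and the endpoint up to a double logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the endpoint Brascamp-Lieb type restriction conjecture for every datum, up to a power of $\log\log$ of the measure of the domain of integration. We deduce global estimates with no loss in the whole open range of exponents. The submanifolds may have any dimensions and need only be $C^{1,\alpha}$, and neither curvature nor the scaling condition is assumed.
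\end{abstract}

\section{Introduction}

\subsection{The Brascamp-Lieb Type Restriction Problem}

For $1\le j\le n$, let $U_j$ be a neighborhood of $0$ in $\R^{m_j}$ and let $\Sigma_j:U_j\to\R^d$ be an immersion. Its extension operator is
\[
E_jg(x)=\int_{U_j}e^{ix\cdot\Sigma_j(\xi)}g(\xi)\dd\xi .
\]
Put $B_j=\mathrm{d}\Sigma_j(0)^*$. The kernel of $B_j$ is the normal space at $\Sigma_j(0)$, and we write $k_j=d-m_j$ for its dimension. Given exponents $p_j>0$, consider the \emph{dimension condition}
\begin{equation}\label{dim}
\dim V\le\sum_jp_j\dim(B_jV)\quad\text{for all subspaces }V\subseteq\R^d
\end{equation}
and the \emph{scaling condition}
\begin{equation}\label{scal}
\sum_jp_jm_j=d .
\end{equation}
By \cite{BCCT}, the Brascamp-Lieb constant $BL(\mathbf B,\mathbf p)$ is finite exactly when both hold. The following conjecture comes from \cite{BBFL}; see also \cite{Zhang, BB}.

\begin{conj}\label{conj}
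Suppose the $\Sigma_j$ are smooth, \eqref{dim} and \eqref{scal} hold, and the $U_j$ are small enough. Then
\begin{equation}\label{global}
\int_{\R^d}\prod_{j=1}^n|E_jg_j|^{2p_j}\lesssim\prod_{j=1}^n\|g_j\|_2^{2p_j}.
\end{equation}
\end{conj}

For $d$ transversal hypersurfaces this is the endpoint conjecture of Bennett, Carbery and Tao \cite{BCT}. Bennett, Bez, Flock and Lee \cite{BBFL} proved \eqref{global} on a ball of radius $R$ with a loss $R^\eps$. Zhang \cite{Zhang} settled the Kakeya analogue at the endpoint, extending Guth's theorem \cite{Guth}, and used it to lower the loss to $(\log R)^\kappa$, as Bennett \cite{Bennett} had done for hypersurfaces. To our knowledge this is the best published bound for general data. Without \eqref{scal}, the estimate with loss $R^\eps$ is recorded in \cite{BDH} and rests on \cite{Maldague, ZK}.

Our main theorem replaces the logarithm by a double logarithm, and the diameter of the domain by its measure.

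\begin{thm}\label{main}
Let $0<\alpha\le1$. Suppose the $\Sigma_j$ are $C^{1,\alpha}$ and \eqref{dim} holds. If the $U_j$ are small enough, there are constants $C$ and $\kappa$ such that for every set $\Omega\subseteq\R^d$ of finite measure and all $g_j\in L^2(U_j)$,
\begin{equation}\label{maineq}
\int_\Omega\prod_{j=1}^n|E_jg_j|^{2p_j}\le C\big(\log\log(100+|\Omega|)\big)^\kappa\prod_{j=1}^n\|g_j\|_2^{2p_j}.
\end{equation}
\end{thm}

Conjecture \ref{conj} asks for $\kappa=0$. We do not prove that, and Section \ref{idea} explains where the remaining loss arises.

\subsection{Global Estimates}

An estimate on balls, however small its loss, does not by itself give any estimate on $\R^d$. The usual $\eps$-removal arguments \cite{Tao99, BG, Bej} need decay of the Fourier transform of surface measure. Without curvature, the closest result we know is Tao's theorem \cite{Tao20}. It treats $d$ sufficiently smooth transversal hypersurfaces, with the endpoint exponents multiplied by $q>1$, and its constant is $(q-1)^{-O(1)}$.

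Because \eqref{maineq} does not see the diameter of $\Omega$, it gives such a theorem for all data, with a much smaller constant.

\begin{cor}\label{cor1}
Under the assumptions of Theorem \ref{main}, for $1<q\le2$,
\[
\int_{\R^d}\prod_{j=1}^n|E_jg_j|^{2qp_j}\lesssim\Big(\log\frac{2}{q-1}\Big)^\kappa\prod_{j=1}^n\|g_j\|_2^{2qp_j},
\]
with an implied constant independent of $q$.
\end{cor}

This determines, apart from its boundary, the set of exponents for which first order information implies a global estimate.

\begin{cor}\label{cor2}
Fix the $B_j$, and let $\mathcal P$ be the set of $\mathbf p\in(0,\infty)^n$ satisfying \eqref{dim}. If $\mathbf p$ is interior to $\mathcal P$, then \eqref{global} holds for all $C^{1,\alpha}$ maps with $\mathrm d\Sigma_j(0)^*=B_j$, once the $U_j$ are small enough. If $\mathbf p\notin\mathcal P$, then \eqref{global} fails for $\Sigma_j=B_j^*$.
\end{cor}

For example, suppose $n\ge2$ and the normal spaces $\ker B_j$ are linearly independent. They may have any dimensions and need not span $\R^d$. Then $\sum_j\dim(V\cap\ker B_j)\le\dim V$, so \eqref{dim} holds with $p_j=\frac1{n-1}$. We obtain
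\[
\Big\|\prod_{j=1}^nE_jg_j\Big\|_{L^q(\R^d)}\lesssim_q\prod_{j=1}^n\|g_j\|_2\qquad\text{for every }q>\frac2{n-1},
\]
and the same bound at $q=\frac2{n-1}$ on $B(0,R)$ with a loss of a power of $\log\log R$. This covers the $n$-linear problem for hypersurfaces for all $n\le d$, and the multilinear $k_j$-restriction problem of \cite{Zhang}.

\subsection{Idea of the Proofs}\label{idea}

The passage from Kakeya to restriction on $B(0,R)$ takes $K\sim\log\log R$ steps. Each step costs a constant, which is the origin of $(\log R)^\kappa$. We make each step cost $1+O(1/K)$, and pay a power of $K$ once at the beginning.

That payment buys two things. We cut the submanifolds into pieces on which the normal space is nearly constant, and we change coordinates so that the datum is within $1/K$ of a geometric one. The second is affordable because of the effective form of Lieb's theorem due to Bennett, Bez, Buschenhenke, Cowling and Flock \cite{BBBCF}. These two operations are the only source of the double logarithm.

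We then need a perturbed Brascamp-Lieb inequality with constant near $1$. As in \cite{Guth, Zhang}, we look for weights whose product is large and whose integrals over planes are small. We build them from the Hessian of a Brenier potential instead of a polynomial. This adapts Barthe's transport argument \cite{Barthe}, and a similar use of Hessians underlies Serre's work \cite{Serre}. The Gaussian localization in each step is a version of Ball's inequality, used as in \cite{BBBCF}.

Finally we pass from balls to general sets. As in \cite{Tao99}, we reduce to a sparse family of balls. With no curvature, the waves need not disperse between them. We use optimal transport a second time, to sort the balls into groups that are transversal to a given normal space. Within such a group the pieces of a wave are almost orthogonal.

\subsection{Outline of the Paper}

Section 2 introduces a class of functions that is stable under all our operations, and Section 3 contains the linear algebra. Section 4 proves the perturbed inequality, Section 5 carries out one step of the induction, and Section 6 treats sparse families. We prove Theorem \ref{main} and its corollaries in Section 7.

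\section{Wave Densities}

We write $\pi_H$ for the orthogonal projection onto a subspace $H$, and measure the distance between subspaces by $\|\pi_H-\pi_{H'}\|$. Let $\gamma_r^H$ be the centered Gaussian probability measure on $H$ with covariance $r^2I$, and let $\gamma_r$ be the density of $\gamma_r^{\R^d}$. If $\eps\le1$ and $\nu$ is a centered Gaussian probability measure with covariance at most $\eps^2r^2I$, then comparison of the densities gives
\begin{equation}\label{gauss}
\gamma_r\le e^{C\eps}\gamma_r*\nu .
\end{equation}
Unless we say otherwise, constants depend only on $d$, $\alpha$, the $p_j$ and the $k_j$.

\begin{defn}
Let $M\ge2$. An \emph{$M$-patch} of dimension $m\ge1$ is a $C^1$ map $\Sigma:U\to\R^d$ on a convex body $U\subset\R^m$, together with a linear map $J:\R^m\to\R^d$, such that
\[
J^*\Sigma(\xi)=\xi,\qquad \|J\|,\ \|\mathrm d\Sigma\|,\ \operatorname{diam}\Sigma(U)\le M,\qquad\|\mathrm d\Sigma(\xi)-\mathrm d\Sigma(\eta)\|\le M|\xi-\eta|^\alpha .
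\]
Its normal spaces are $N(\xi)=\ker\mathrm d\Sigma(\xi)^*$, and its extension operator is $E_\Sigma$.

For a set $\cN$ of $(d-m)$-dimensional subspaces, $\cW(\cN,M)$ is the set of functions
\[
f=\int|E_{\Sigma_a}g_a|^2\dd\mu(a)\qquad\text{with}\qquad\int\|g_a\|_2^2\dd\mu(a)\le1 .
\]
Here $(\Sigma_a,J_a,g_a)$ is a measurable family on a $\sigma$-finite measure space, and each $\Sigma_a$ is an $M$-patch with all its normal spaces in $\cN$.
\end{defn}

Since $\operatorname{diam}U\le M^2$, these functions are uniformly bounded. Translating $E_\Sigma g$ amounts to modulating $g$. So we remain in $\cW(\cN,M)$ if we convolve each $|E_{\Sigma_a}g_a|^2$ with a probability measure, which may depend on $a$.

If $L$ is invertible, then $f\circ L^{-1}\in\cW(L\cN,M\max(\|L\|,\|L^{-1}\|))$. To see this, replace $\Sigma$ by $(L^{-1})^*\Sigma$ and $J$ by $LJ$.

\begin{lem}\label{window}
Let $\|\psi\|_{L^2(\R^m)}=1$ and $\psi_b=\psi(\cdot-b)$. Let $\nu$ be the image under $-J$ of the probability measure $(2\pi)^{-m}|\widehat\psi(y)|^2\dd y$. Then
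\[
\int_{\R^m}|E_\Sigma(\psi_bg)|^2\dd b=|E_\Sigma g|^2*\nu,\qquad\int_{\R^m}\|\psi_bg\|_2^2\dd b=\|g\|_2^2 .
\]
\end{lem}

\begin{proof}
Since $y\cdot\xi=Jy\cdot\Sigma(\xi)$, Fourier inversion gives
\[
E_\Sigma(\psi_bg)(x)=(2\pi)^{-m}\int\widehat\psi(y)e^{-iy\cdot b}E_\Sigma g(x+Jy)\dd y .
\]
Apply Plancherel's theorem in $b$. The second identity is Fubini's theorem.
\end{proof}

\begin{lem}\label{locconst}
For $f\in\cW(\cN,M)$ there is $\tilde f\in\cW(\cN,M)$ such that $f(x)\lesssim(Mr)^d\,\tilde f*\gamma_r(x')$ whenever $r\ge1$ and $|x-x'|\le1$.
\end{lem}

\begin{proof}
The spectrum of $E_\Sigma g$ lies in a ball of radius $M$. Hence $E_\Sigma g=E_\Sigma g*\varphi$ with $|\varphi(y)|\lesssim M^d(1+M|y|)^{-d-1}$. Let $\omega$ be the probability density proportional to $(1+|y|)^{-d-1}$. By Cauchy-Schwarz, $f(x)\lesssim M^df*\omega(x')$. As $\omega\lesssim r^d\omega*\gamma_r$, we can take $\tilde f=f*\omega$.
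\end{proof}

\section{Linear Algebra Preliminaries}

Conditions \eqref{dim} and \eqref{scal} depend only on the subspaces $H_j=\ker B_j$, since $\dim B_jV=\dim(V+H_j)-\dim H_j$. We first remove the need for \eqref{scal}, using critical subspaces as in \cite{BCCT}.

\begin{lem}\label{split}
Suppose $(H_j,p_j)_j$ satisfies \eqref{dim}. Then there are finitely many subspaces $H_{j,i}\supseteq H_j$ and numbers $p_{j,i}>0$, with $\sum_ip_{j,i}=p_j$, such that $(H_{j,i},p_{j,i})_{j,i}$ satisfies \eqref{dim} and \eqref{scal}.
\end{lem}

\begin{proof}
The function $s(V)=\sum_jp_j(\dim(V+H_j)-\dim H_j)-\dim V$ is nonnegative and submodular, and $s(0)=0$. So there is a largest subspace $V_0$ with $s(V_0)=0$. If $V_0=\R^d$ we are done. Otherwise $V_0+H_j\ne\R^d$ for some $j$, for if not then $s(\R^d)=\dim V_0-d<0$.

Choose $e\notin V_0+H_j$, and transfer weight $t$ from $H_j$ to $H_j+\R e$. This lowers $s(V)$ by $t$ if $e\in V+H_j$, and leaves it unchanged otherwise. No zero of $s$ is affected, and $s$ takes finitely many values. Hence there is a largest $t\in(0,p_j]$ that keeps $s\ge0$, and we use it.

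If $t<p_j$, a new zero appears and $V_0$ grows. This happens at most $d$ times. If $t=p_j$, the number of subspaces is unchanged and their total dimension grows. So repeating the operation ends with $V_0=\R^d$.
\end{proof}

From here through Proposition \ref{neargeom} we assume \eqref{scal}, together with
\begin{equation}\label{standing}
k_j<d,\qquad p_j\le1,\qquad P:=\sum_jp_j>1 .
\end{equation}
Thus $\sum_jp_jk_j=(P-1)d$. We allow $k_j=0$, with the convention that a point has measure $1$ and an empty determinant equals $1$.

\begin{defn}
A tuple $\mathbf H=(H_1,\dots,H_n)$ with $\dim H_j=k_j$ is \emph{$\eps$-geometric} if
\[
\Big\|\sum_jp_j\pi_{H_j}-(P-1)I\Big\|=\Big\|\sum_jp_j\pi_{H_j^\perp}-I\Big\|\le\eps .
\]
\end{defn}

Bounds of the next kind are familiar from operator scaling \cite{GGOW}. We write $A|_H$ for the restriction of the quadratic form $A$ to $H$.

\begin{lem}\label{det}
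There is $\eps_0>0$ such that, if $\eps\le\eps_0$ and $\mathbf H$ is $\eps$-geometric, then every positive semidefinite $A$ satisfies
\[
\prod_j\det(A|_{H_j})^{p_j}\ge e^{-C\eps}(\det A)^{P-1}.
\]
In particular $\prod_j|\pi_{H_j}\cE|^{p_j}\gtrsim|\cE|^{P-1}$ for every ellipsoid $\cE$.
\end{lem}

\begin{proof}
We may assume $A$ has an orthonormal eigenbasis $e_i$ with eigenvalues $\lambda_i>0$. By the Cauchy-Binet formula,
\[
\det(A|_{H_j})=\sum_{|I|=k_j}\mu_j(I)\prod_{i\in I}\lambda_i ,
\]
where $\mu_j$ is a probability vector with $\sum_{I\ni i}\mu_j(I)=\langle\pi_{H_j}e_i,e_i\rangle$. Define the linear map $\mathcal A(\mu)=\big(\sum_jp_j\sum_{I\ni i}\mu_j(I)\big)_i$, and let $\mathbf b=(P-1,\dots,P-1)$. Then $|\mathcal A(\mu)-\mathbf b|\lesssim\eps$.

Let $S=\{(j,I):\mu_j(I)\ge\eps\}$, and let $\Delta_S$ be the polytope of tuples of probability vectors supported in $S$. The point $\mu$ is within $O(\eps)$ of $\Delta_S$, so $\mathbf b$ is within $O(\eps)$ of $\mathcal A(\Delta_S)$. There are finitely many possible $S$. Hence $\mathbf b\in\mathcal A(\Delta_S)$ if $\eps_0$ is small.

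Hoffman's bound \cite{Hoffman} says that the distance from a point of $\Delta_S$ to the nonempty set $\Delta_S\cap\mathcal A^{-1}(\mathbf b)$ is at most a constant times its error in the equation. So there is $\nu\in\Delta_S$ with $\mathcal A(\nu)=\mathbf b$ and $|\nu-\mu|\lesssim\eps$. By Jensen's inequality,
\[
\log\det(A|_{H_j})\ge\sum_I\nu_j(I)\sum_{i\in I}\log\lambda_i-\sum_I\nu_j(I)\log\frac{\nu_j(I)}{\mu_j(I)} .
\]
The last sum is at most $\sum_{I:(j,I)\in S}\big[(\nu_j-\mu_j)^2/\mu_j+(\nu_j-\mu_j)\big](I)\lesssim\eps$. Multiply by $p_j$, sum in $j$, and use $\mathcal A(\nu)=\mathbf b$.

For the last claim, write $\cE$ as a translate of $A^{1/2}B(0,1)$. Then $|\pi_H\cE|\sim\det(A|_H)^{1/2}$.
\end{proof}

We need two published facts. Let $L_j:\R^d\to\R^{m_j}$ satisfy $L_jL_j^*=I$, and for positive definite $A_j$ put
\[
\Phi(\mathbf A)=\det\Big(\sum_jp_jL_j^*A_jL_j\Big)\Big/\prod_j(\det A_j)^{p_j}.
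\]
Testing on Gaussians gives $\Phi\ge BL(\mathbf L,\mathbf p)^{-2}$. By \cite[Theorem 1.3]{BBBCF}, there are $C_*$ and $\delta_0$, independent of $\mathbf L$, such that for $\delta<\delta_0$ some $\mathbf A$ with $\|A_j^{\pm1}\|\le\delta^{-C_*}$ has $\Phi(\mathbf A)\le BL(\mathbf L,\mathbf p)^{-2}+\delta$. By \cite[Theorem 1.1]{BBFL}, $BL(\cdot,\mathbf p)$ is bounded near any datum where it is finite.

\begin{lem}\label{position}
Suppose $\mathbf H^0$ satisfies \eqref{dim} and \eqref{scal}. There are neighborhoods $\cN_j^0$ of $H_j^0$ and a constant $C$, depending on $\mathbf H^0$, with the following property. For every $\mathbf H\in\prod_j\cN_j^0$ and $\eps\le\frac12$ there is a linear map $L$ with $\|L^{\pm1}\|\le\eps^{-C}$ such that $L\mathbf H$ is $\eps$-geometric.
\end{lem}

\begin{proof}
Take $L_j$ as above with kernel $H_j$. Near $\mathbf H^0$ the two facts give $\mathbf A$ with $\log\Phi(\mathbf A)\le\inf\log\Phi+C\delta$ and $\|A_j^{\pm1}\|\le\delta^{-C_*}$. Put
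\[
S=\sum_jp_jL_j^*A_jL_j,\qquad G_j=A_j^{1/2}L_jS^{-1/2}.
\]
Then $\sum_jp_jG_j^*G_j=I$ and $\ker G_j=S^{1/2}H_j$.

For a small symmetric $Y$, replacing $A_j$ by $A_j^{1/2}(I+Y)A_j^{1/2}$ changes $\log\Phi$ by
\[
p_j\operatorname{tr}\big(Y(G_jG_j^*-I)\big)+O(\|Y\|^2).
\]
This is at least $-C\delta$. Taking $Y=-c(G_jG_j^*-I)$ with $c$ small gives $\|G_jG_j^*-I\|\lesssim\delta^{1/2}$. So $G_j^*G_j$ is within $O(\delta^{1/2})$ of the projection onto $(\ker G_j)^\perp$, and $S^{1/2}\mathbf H$ is $O(\delta^{1/2})$-geometric.

By \eqref{dim} we have $\bigcap_jH_j^0=0$, so $\sum_jp_jL_j^*L_j$ is uniformly positive definite near $\mathbf H^0$. Hence $\|S^{\pm1}\|\lesssim\delta^{-C_*}$. Take $\delta=c\eps^2$ and $L=S^{1/2}$.
\end{proof}

In Sections 4 to 6 we fix $\eps\le\eps_0$ and sets $\cN_j$ such that \emph{every tuple in $\prod_j\cN_j$ is $\eps$-geometric}. We write $\cW_j=\cW(\cN_j,M)$.

\section{A Perturbed Inequality with Constant Near One}

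We use the following standard results; see \cite{Brenier, McCann}. Given probability measures with finite second moments, the first absolutely continuous, the gradient of some convex function $v$ pushes the first onto the second. If they have densities $\rho$ and $\gamma$, then $\rho=\gamma(\nabla v)\det D^2v$ holds $\rho$-almost everywhere, where $D^2v$ is the Hessian in the sense of Alexandrov. Also, any convex $\psi$ on an open convex subset of $\R^k$ and any Borel $G\ge0$ satisfy
\begin{equation}\label{area}
\int G(\nabla\psi)\det D^2\psi\le\int_{\R^k}G .
\end{equation}

\begin{prop}\label{slab}
Let $u_j(x)=\int\phi_{j,a}(\pi_{H_{j,a}^\perp}x)\dd\mu_j(a)$, where $H_{j,a}\in\cN_j$ and $\phi_{j,a}\ge0$. Then
\[
\int_{\R^d}\prod_ju_j^{p_j}\le e^{C\eps}\prod_j\Big(\int\|\phi_{j,a}\|_{L^1(H_{j,a}^\perp)}\dd\mu_j(a)\Big)^{p_j}.
\]
\end{prop}

\begin{proof}
Let $\rho$ be a probability density that is positive on an open ball and zero elsewhere. Let $\nabla v$ push $\rho$ onto $\gamma_1$, and put $\theta=(P-1)/(P-1+\eps)$. At points of the ball where $v$ is twice differentiable, define
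\[
w_j(x)=\inf_{H\in\cN_j}(2\pi)^{-k_j/2}e^{-\theta|\pi_H\nabla v(x)|^2/2}\det\big(D^2v(x)|_H\big),
\]
and put $w_j=0$ elsewhere. For every tuple in $\prod_j\cN_j$ we have $\theta\sum_jp_j|\pi_{H_j}y|^2\le(P-1)|y|^2$. Together with Lemma \ref{det}, this gives almost everywhere
\begin{equation}\label{lower}
\prod_jw_j^{p_j}\ge e^{-C\eps}\rho^{P-1}.
\end{equation}

Let $T$ be a translate of some $H\in\cN_j$. The restriction of $v$ to $T$ is convex. Wherever $v$ is twice differentiable, this restriction has gradient $\pi_H\nabla v$ and Hessian $D^2v|_H$. So \eqref{area} gives $\int_Tw_j\le\theta^{-k_j/2}\le e^{C\eps}$. By Fubini's theorem,
\[
\int u_jw_j\le e^{C\eps}\int\|\phi_{j,a}\|_1\dd\mu_j(a).
\]
By \eqref{lower} and H\"older's inequality,
\[
\int\Big(\prod_ju_j^{p_j}\Big)^{1/P}\rho^{1-1/P}\le e^{C\eps}\prod_j\Big(\int u_jw_j\Big)^{p_j/P}.
\]
The supremum of the left side over $\rho$ is $\big(\int\prod_ju_j^{p_j}\big)^{1/P}$.
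\end{proof}

\section{One Step of the Induction on Scales}

Fix a finite set $Z\subset\R^d$ and $\Lambda>0$. Define
\begin{equation}\label{defC}
w(x)=\sum_{z\in Z}e^{-|x-z|^2/2\Lambda^2},\qquad\cC(r)=\sup_{f_j\in\cW_j}\int w\prod_j(f_j*\gamma_r)^{p_j}.
\end{equation}
This is finite, because $\cW_j$ is uniformly bounded.

\begin{prop}\label{step}
If $\eps_0$ is small enough, there is $C_0$ such that $\cC(r)\le e^{C\eps}\cC(s)$ whenever
\[
r\ge r_0:=(M/\eps)^{C_0},\qquad0<s\le\min(r^{1+\alpha/2},\eps\Lambda).
\]
\end{prop}

\begin{proof}
Let $f_j\in\cW_j$, and put $\ell=s/\eps$ and $\tau=M/(\eps r)$.

\emph{Step 1: smoothing along normal spaces.} Consider one term $|E_\Sigma g|^2$ of $f_j$. Apply Lemma \ref{window} with $\psi>0$ and $\psi^2$ the Gaussian density of covariance $\tau^2I$, and write $F_b=E_\Sigma(\psi_bg)$. The measure $\nu$ is Gaussian with covariance at most $(M/\tau)^2I=\eps^2r^2I$. By \eqref{gauss},
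\begin{equation}\label{s1}
|E_\Sigma g|^2*\gamma_r\le e^{C\eps}\int|F_b|^2*\gamma_r\dd b .
\end{equation}

Let $\bar b$ be the point of $U$ nearest to $b$, and let $H_b=N(\bar b)$. For $h\in H_b$ and $\xi\in U$, Taylor's formula gives
\[
|h\cdot(\Sigma(\xi)-\Sigma(\bar b))|\le M|h||\xi-\bar b|^{1+\alpha}\le M|h||\xi-b|^{1+\alpha}.
\]
We have the identity
\[
F_b(x)=e^{-ih\cdot\Sigma(\bar b)}F_b(x+h)+E_\Sigma g_{b,h}(x),\qquad g_{b,h}=\big(1-e^{ih\cdot(\Sigma-\Sigma(\bar b))}\big)\psi_bg .
\]
Square it and average in $h$ to get
\begin{equation}\label{s2}
|F_b|^2\le(1+\eps)|F_b|^2*\gamma_\ell^{H_b}+\frac2\eps\int|E_\Sigma g_{b,h}|^2\dd\gamma_\ell^{H_b}(h).
\end{equation}
The last term is made of waves on the same patch, and
\[
\frac2\eps\iint\|g_{b,h}\|_2^2\dd\gamma_\ell^{H_b}(h)\dd b\lesssim\eps^{-1}M^2\ell^2\tau^{2+2\alpha}\|g\|_2^2\le(M/\eps)^7r^{-\alpha}\|g\|_2^2 .
\]
If $C_0$ is large, the left side is at most $\eta\|g\|_2^2$, where $\eta=\eps^{1/\min_jp_j}$.

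Combine \eqref{s1} and \eqref{s2}, and integrate over all terms of $f_j$. This gives
\[
f_j*\gamma_r\le e^{C\eps}\big(u_j+\eta\,e_j*\gamma_r\big),\qquad u_j=\int q_a*\gamma_\ell^{H_a}\dd\mu_j(a),
\]
where $e_j\in\cW_j$. Here $a$ includes the parameter $b$, and we have $q_a=|F_b|^2*\gamma_r$ and $H_a=H_b\in\cN_j$. Note that $u_j=f_j'*\gamma_r$ for some $f_j'\in\cW_j$.

Since $p_j\le1$, we can expand the product using $(x+y)^{p_j}\le x^{p_j}+y^{p_j}$. Every term that contains an $e_j$ contributes at most $\eps\,\cC(r)$. Therefore
\begin{equation}\label{s3}
\int w\prod_j(f_j*\gamma_r)^{p_j}\le e^{C\eps}\int w\prod_ju_j^{p_j}+C\eps\,\cC(r).
\end{equation}

\emph{Step 2: localization.} Fix $z\in\R^d$, and put
\[
\Gamma_H(x)=\exp\Big(-\frac{|\pi_{H^\perp}(x-z)|^2+\eps|\pi_H(x-z)|^2}{2s^2}\Big),\qquad\Gamma_j=\inf_{H\in\cN_j}\Gamma_H .
\]
Let $s'=s(1+(P+1)\eps)^{-1/2}$. Since all tuples are $\eps$-geometric,
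\begin{equation}\label{s4}
\prod_j\Gamma_j(x)^{p_j}\ge e^{-|x-z|^2/2s'^2}\ge e^{-C\eps}(2\pi s^2)^{d/2}\gamma_{s'}(x-z).
\end{equation}

Put $\ell'=(1+\eps)^{1/2}\ell$. As $s^2/\eps=\eps\ell^2$, for $x,y,y'\in H$ we have
\[
\frac{|x-y|^2}{\ell^2}+\frac{\eps|x-y'|^2}{s^2}\ge\frac{|y-y'|^2}{\ell'^2}.
\]
With $H=H_a$ and $x_\perp=\pi_{H^\perp}x$, it follows that $(q_a*\gamma_\ell^H)(x)\Gamma_H(x)\le e^{C\eps}\phi_a(x_\perp)$, where
\[
\phi_a(x_\perp)=(q_a*\gamma_{\ell'}^H)(\pi_Hz+x_\perp)\,e^{-|x_\perp-\pi_{H^\perp}z|^2/2s^2}.
\]
Let $t=(\ell'^2-s^2)^{1/2}$. Then
\[
\|\phi_a\|_1=(2\pi s^2)^{m_j/2}(q_a*\gamma_{\ell'}^H*\gamma_s^{H^\perp})(z)=(2\pi s^2)^{m_j/2}(q_a*\gamma_t^H*\gamma_s)(z).
\]
The function $f_j''=\int q_a*\gamma_t^{H_a}\dd\mu_j(a)$ lies in $\cW_j$ and does not depend on $z$.

We have $u_j\Gamma_j\le e^{C\eps}\int\phi_a\dd\mu_j(a)$. So \eqref{s4}, Proposition \ref{slab} and \eqref{scal} give
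\[
\int\prod_ju_j(x)^{p_j}\gamma_{s'}(x-z)\dd x\le e^{C\eps}\prod_j\big(f_j''*\gamma_s(z)\big)^{p_j}.
\]
Since $s'\le\eps\Lambda$, \eqref{gauss} gives $w\le e^{C\eps}w*\gamma_{s'}$. Integrating against $w(z)\dd z$, we find that $\int w\prod_ju_j^{p_j}\le e^{C\eps}\cC(s)$. Insert this in \eqref{s3}, take the supremum over the $f_j$, and absorb the last term.
\end{proof}

\section{Sparse Families of Balls}

Let $N\ge2$, and put
\[
\tau=(MN)^{-C_1},\qquad D=(MN)^{C_2},
\]
where $C_1$ is a large constant and $C_2$ is large compared with $C_1$. We begin with the almost orthogonality statement. In it, $c>0$ is any fixed constant, on which $C_1$ may depend.

\begin{lem}\label{bessel}
Let $\Sigma$ be an $M$-patch of dimension $m$ with $\operatorname{diam}U\le\tau$, and let $H=N(\xi_0)$ be one of its normal spaces. Suppose that at most $N$ points $z_i$ satisfy
\[
|z_i-z_l|\ge DR,\qquad|\pi_{H^\perp}(z_i-z_l)|\ge\frac cN|z_i-z_l|\qquad(i\ne l).
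\]
Then $\sum_iR^m\,|E_\Sigma g|^2*\gamma_{2R}(z_i)\lesssim M^{2d}\|g\|_2^2$.
\end{lem}

\begin{proof}
Since $\mathrm d\Sigma(\xi_0)^*J=I$, each $x$ is uniquely $Jy+h$ with $h\in H$, and $y=\mathrm d\Sigma(\xi_0)^*x$. We have
\[
M^{-1}|\pi_{H^\perp}x|\le|y|\le M|x|,\qquad|h|\le2M^2|x|,\qquad\mathrm dx\le M^m\dd y\dd h .
\]
The map $\Theta=\pi_H\Sigma$ is $M\tau^\alpha$-Lipschitz on $U$. Extend it to $\R^m$ by composing with the nearest point projection onto $U$. The Fourier multipliers $V_h$ with symbols $e^{ih\cdot\Theta}$ form a unitary group on $L^2(\R^m)$. Moreover $E_\Sigma g(Jy+h)=V_hG(y)$, where $G=E_\Sigma g\circ J$ has $\|G\|_2\sim\|g\|_2$.

Write $z_i=Jy_i+h_i$. Let $\chi_i(y)=e^{-|y-y_i|^2/32M^2R^2}$ and $T_i=\chi_iV_{h_i}$. Then
\begin{equation}\label{b1}
|E_\Sigma g|^2*\gamma_{2R}(z_i)\lesssim M^mR^{-d}\int_He^{-|h|^2/64M^4R^2}\|T_iV_hG\|_2^2\dd h .
\end{equation}

For $i\ne l$ we have $T_iT_l^*=\chi_iV\chi_l$ with $V=V_{h_i-h_l}$. Put $\zeta=\pi(y_i-y_l)/|y_i-y_l|^2$, so that $|\zeta|\lesssim MN/|z_i-z_l|$. Let $Q$ be multiplication by $e^{i\zeta\cdot(y-y_l)}$. Conjugation by $Q$ translates the symbol of $V$ by $\zeta$, so
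\[
\|QVQ^{-1}-V\|\le|h_i-h_l|M\tau^\alpha|\zeta|\lesssim M^4N\tau^\alpha .
\]
On the other hand, $e^{i\zeta\cdot(y-y_l)}$ equals $1$ at $y_l$ and $-1$ at $y_i$. Hence
\[
\|Q^{-1}\chi_l-\chi_l\|+\|\chi_iQ+\chi_i\|\lesssim MR|\zeta|\lesssim M^2N/D .
\]
So $\chi_iQVQ^{-1}\chi_l$ is close to both $\chi_iV\chi_l$ and $-\chi_iV\chi_l$. By the choice of $\tau$ and $D$, this gives $\|T_iT_l^*\|\le1/N$.

Schur's test now yields $\sum_i\|T_iV_hG\|_2^2\le2\|G\|_2^2$. Sum \eqref{b1} over $i$ and integrate in $h$.
\end{proof}

\begin{prop}\label{far}
Let $R\ge D$, and suppose that at most $N$ points $z_i$ satisfy $|z_i-z_l|\ge DR$ for $i\ne l$. Then for all $f_j\in\cW_j$,
\[
R^d\sum_i\prod_j\big(f_j*\gamma_R(z_i)\big)^{p_j}\lesssim M^{2dP}.
\]
\end{prop}

\begin{proof}
Put $b_{j,i}=R^{m_j}f_j*\gamma_R(z_i)$, $a_i=\prod_jb_{j,i}^{p_j}$ and $S=\sum_ia_i$. By \eqref{scal}, $S$ is the quantity to be bounded. We may assume $S>0$.

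Choose a probability vector $(\sigma_i)$ with $\sigma_i\ge\frac12(a_i/S+1/N)$. Take a convex function on the unit ball whose gradient pushes the uniform measure onto $\sum_i\sigma_i\delta_{z_i}$. It is a maximum of affine functions with gradients $z_i$. The set $K_i$ where the $i$-th one attains the maximum is convex, with $|K_i|\sim\sigma_i$, and
\[
(z_i-z_l)\cdot(y-y')\ge0\qquad(y\in K_i,\ y'\in K_l).
\]
By John's theorem there is an ellipsoid $\cE_i$ with $|\cE_i|\gtrsim\sigma_i$ whose concentric double lies in $K_i$. Its semi-axes are at most $1$, so they are all $\gtrsim1/N$. Hence $\cE_i+B(0,2c/N)\subseteq K_i$ for some $c=c(d)$, and
\[
(z_i-z_l)\cdot(y-y')\ge\frac{2c}N|z_i-z_l|\qquad(y\in\cE_i,\ y'\in\cE_l).
\]
If $\pi_Hy=\pi_Hy'$, the left side is at most $2|\pi_{H^\perp}(z_i-z_l)|$. So for every $H$ and every $t\in H$, the points $\{z_i:t\in\pi_H\cE_i\}$ satisfy the hypothesis of Lemma \ref{bessel}.

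Put $w_{j,i}=\inf_{H\in\cN_j}|\pi_H\cE_i|$. Let $\Sigma$ be an $M$-patch with $\operatorname{diam}U\le\tau$ and normal spaces in $\cN_j$. Apply Lemma \ref{bessel} for each $t$ in the unit ball of $H=N(\xi_0)$, and integrate in $t$. This gives
\begin{equation}\label{f1}
\sum_iw_{j,i}R^{m_j}|E_\Sigma g|^2*\gamma_{2R}(z_i)\lesssim M^{2d}\|g\|_2^2 .
\end{equation}

For a general patch, use Lemma \ref{window} with $\psi$ the normalized indicator of a cube of diameter $\tau$. At least half the mass of $\nu$ lies in $B(0,CM/\tau)\subseteq B(0,R)$, so $\gamma_R\lesssim\gamma_{2R}*\nu$. Therefore
\[
|E_\Sigma g|^2*\gamma_R\lesssim\int|E_\Sigma(\psi_bg)|^2*\gamma_{2R}\dd b ,
\]
and \eqref{f1} applies to each $\psi_bg$. We conclude that $\sum_iw_{j,i}b_{j,i}\lesssim M^{2d}$.

By Lemma \ref{det}, $\prod_jw_{j,i}^{p_j}\gtrsim(a_i/S)^{P-1}$. H\"older's inequality finishes the proof:
\[
S^{1/P}=\sum_ia_i^{1/P}(a_i/S)^{1-1/P}\lesssim\sum_i\prod_j(w_{j,i}b_{j,i})^{p_j/P}\lesssim M^{2d}.\qedhere
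\]
\end{proof}

The separation needed above is only $DR$, rather than a power of $R$. This lets us find a sparse family at a moderate scale that carries a fixed fraction of the mass.

\begin{lem}\label{sparse}
Let $\mu$ be a probability measure supported on at most $N$ points. There are $R$ with $D\le R\le D^{C\log N}$, and at most $N$ points $z_i$ at mutual distances at least $DR$, such that $\mu\big(\bigcup_iB(z_i,R)\big)\ge\frac18$.
\end{lem}

\begin{proof}
Call a point $x$ of the support \emph{$t$-good} if $\mu(B(x,D^{t+1}))\le2\mu(B(x,D^t))$. The points with $\mu(\{x\})\ge\frac1{2N}$ carry at least half the mass. Each of them fails to be $t$-good for at most $\log_2(2N)$ positive integers $t$. So for some $1\le t\le2\lceil\log_2(2N)\rceil$, the $t$-good points have mass at least $\frac14$.

Let $R=D^t$, and take a maximal $DR$-separated set $\{z_i\}$ of $t$-good points. Then
\[
\frac14\le\sum_i\mu(B(z_i,DR))\le2\sum_i\mu(B(z_i,R)),
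\]
and the balls $B(z_i,R)$ are disjoint.
\end{proof}

\section{Proof of Theorem \ref{main} and Its Corollaries}

We first treat nearly geometric data.

\begin{prop}\label{neargeom}
Let $\eps\le\eps_0$, and suppose every tuple in $\prod_j\cN_j$ is $\eps$-geometric. Let $N\ge100$ be an integer with $\eps\log\log(NM)\le1$. Then for $f_j\in\cW(\cN_j,M)$ and $|\Omega|\le N$,
\[
\int_\Omega\prod_jf_j^{p_j}\lesssim(M/\eps)^C .
\]
\end{prop}

\begin{proof}
Put $\rho=\prod_jf_j^{p_j}$. It suffices to prove
\begin{equation}\label{lattice}
\sum_{x\in X}\rho(x)\lesssim(M/\eps)^C
\end{equation}
whenever $X$ is a set of at most $N$ points in a translate of $\mathbb Z^d$. Indeed, for $y\in[0,1)^d$ let $N(y)=\#(\Omega\cap(y+\mathbb Z^d))$. Cut this intersection into $\lceil N(y)/N\rceil$ such sets, apply \eqref{lattice}, and integrate in $y$, using $\int N(y)\dd y=|\Omega|$.

Apply Lemma \ref{sparse} to the probability measure on $X$ with masses proportional to $\rho(x)$. We get $R$ and $Z=\{z_i\}$, with $\log\log R\lesssim\log\log(NM)\le1/\eps$. Define $w$ and $\cC$ by \eqref{defC} with this $Z$ and $\Lambda=R/\eps$.

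The balls $B(x,\frac12)$ with $x\in X\cap\bigcup_iB(z_i,R)$ are disjoint, and $w\gtrsim1$ on them. By Lemma \ref{locconst},
\[
\sum_{x\in X}\rho(x)\lesssim(Mr_0)^{dP}\cC(r_0).
\]
Starting from $r_0$, the rule $r\mapsto\min(r^{1+\alpha/2},R)$ reaches $R$ in $O(\log\log R)=O(1/\eps)$ steps. So Proposition \ref{step} gives $\cC(r_0)\lesssim\cC(R)$.

Finally, apply Proposition \ref{far} to the points $z_i+y$ for each $y\in\R^d$, and integrate against $e^{-|y|^2/2\Lambda^2}$. This gives
\[
\cC(R)\lesssim\Lambda^dR^{-d}M^{2dP}=\eps^{-d}M^{2dP}.
\]
Since $r_0=(M/\eps)^{C_0}$, we have proved \eqref{lattice}.
\end{proof}

Next we treat general data that satisfy the scaling condition. From now on constants may also depend on the base datum and on the $C^{1,\alpha}$ bounds.

\begin{thm}\label{classthm}
Suppose $\mathbf H^0$ satisfies \eqref{dim} and \eqref{scal}, with all $k_j<d$. There are neighborhoods $\cN_j^0$ of $H_j^0$ and $\kappa$ such that for every $M_0\ge2$ and all $f_j\in\cW(\cN_j^0,M_0)$,
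\[
\int_\Omega\prod_jf_j^{p_j}\lesssim_{M_0}\big(\log\log(100+|\Omega|)\big)^\kappa .
\]
\end{thm}

\begin{proof}
Taking $V=H_j^0$ in \eqref{dim} gives $k_j\le d-p_jm_j$, so $p_j\le1$. By \eqref{scal}, $P\ge1$, with equality only if all $m_j=d$. In that case $\int f_j\lesssim_{M_0}1$ by Plancherel's theorem, and H\"older's inequality suffices. So we may assume \eqref{standing}.

Take the $\cN_j^0$ from Lemma \ref{position}. Put $\eps=\eps_1/\log\log(100+|\Omega|)$ and $\theta=\eps^{C_3}$, where $\eps_1$ is small and $C_3$ is large.

Fix a $\theta$-net of $\cN_j^0$ with $O(\theta^{-C})$ elements. The normal space of an $M_0$-patch is a H\"older function of $\xi$. So a grid of cubes cuts each patch into $O(\theta^{-C})$ patches, on each of which it varies by at most $\theta$. Apply Cauchy-Schwarz to the pieces, and sort them by a nearby net point. This gives
\[
f_j\lesssim\theta^{-C}\sum_Hf_{j,H},\qquad f_{j,H}\in\cW(\cN(H),M_0),
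\]
where $H$ runs over the net and $\cN(H)$ is its $2\theta$-neighborhood. There are $O(\theta^{-C})$ tuples $\mathbf H$ of net points. It is therefore enough to bound $\int_\Omega\prod_jf_{j,H_j}^{p_j}$ by a power of $1/\eps$ for each of them.

Lemma \ref{position} gives $L$ with $\|L^{\pm1}\|\le\eps^{-C}$ such that $L\mathbf H$ is $\frac\eps2$-geometric. The map $L$ increases distances between subspaces by a factor at most $\|L\|\|L^{-1}\|$. So if $C_3$ is large, every tuple in $\prod_jL\cN(H_j)$ is $\eps$-geometric.

We have $f_{j,H_j}\circ L^{-1}\in\cW(L\cN(H_j),M)$ with $M=M_0\eps^{-C}$, and
\[
|L\Omega|\le N:=\lceil\eps^{-Cd}(100+|\Omega|)\rceil .
\]
If $\eps_1$ is small, then $\eps\le\eps_0$ and $\eps\log\log(NM)\le1$. Proposition \ref{neargeom} applies on $L\Omega$, and undoing the change of variables costs at most $\eps^{-Cd}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
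Normalize $\|g_j\|_2=1$. Apply Lemma \ref{split} to $H_j=\ker B_j$, and write
\[
\prod_j|E_jg_j|^{2p_j}=\prod_{j,i}|E_jg_j|^{2p_{j,i}}.
\]
The factors with $H_{j,i}=\R^d$ are bounded and contribute nothing to \eqref{dim} or \eqref{scal}, so we discard them. Theorem \ref{classthm}, applied to the remaining system, provides neighborhoods $\cN_{j,i}^0$. It remains to dominate $|E_jg_j|^2$ by a constant multiple of an element of $\cW(\cN_{j,i}^0,M_0)$.

Let $J'$ and $J''$ be linear isometries from Euclidean spaces onto $H_{j,i}^\perp$ and $H_{j,i}\cap H_j^\perp$. Their ranges together span the tangent space at $\Sigma_j(0)$. So $(\xi',\xi'')=(J'^*\Sigma_j,J''^*\Sigma_j)$ is a $C^{1,\alpha}$ coordinate system near $0$. Passing to it multiplies $g_j$ by a Jacobian that is bounded above and below.

On a small cube in these coordinates, each slice $\xi''=\mathrm{const}$ is an $M_0$-patch with linear map $J'$, and its normal spaces lie in $\cN_{j,i}^0$. Take $U_j$ so small that it is mapped into this cube for every $i$. Then Cauchy-Schwarz in $\xi''$ gives the required domination.
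\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Normalize $\|g_j\|_2=1$, and let $\rho^*$ be the decreasing rearrangement of the bounded function $\prod_j|E_jg_j|^{2p_j}$. By Theorem \ref{main},
\[
\int_0^s\rho^*\lesssim(\log\log(100+s))^\kappa ,
\]
and hence $\rho^*(t)\lesssim\min(1,t^{-1/2})$. With $\beta=(q-1)/2$,
\begin{align*}
\int_0^\infty(\rho^*)^q&\lesssim\int_0^\infty\min(1,t^{-\beta})\rho^*(t)\dd t=\int_1^\infty\beta s^{-\beta-1}\int_0^s\rho^*(t)\dd t\dd s\\
&\lesssim\int_0^\infty e^{-v}\big(\log\log(100+e^{v/\beta})\big)^\kappa\dd v\lesssim\Big(\log\frac1\beta\Big)^\kappa .\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
If $\mathbf p$ is interior to $\mathcal P$, then $\mathbf p/q\in\mathcal P$ for some $q\in(1,2]$, and Corollary \ref{cor1} applies.

For the converse, let $\Sigma_j=B_j^*$ and fix a subspace $V$. For small $c$ and large $R$, let $g_j$ be the indicator of $\{|\xi|\le c,\ |\pi_{B_jV}\xi|\le c/R\}$. Then $\|g_j\|_2^2\sim R^{-\dim B_jV}$, and $|E_jg_j|\gtrsim\|g_j\|_2^2$ on the unit neighborhood of $V\cap B(0,R)$. So \eqref{global} implies $R^{\dim V}\lesssim R^{\sum_jp_j\dim B_jV}$. Letting $R\to\infty$ gives \eqref{dim}.
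\end{proof}

\end{document}
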